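\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sub}{\mathrm{Sub}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathfrak{u}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\actson}{\curvearrowright}

\begin{document}

\title[Stationary Actions beyond Furstenberg Measures]{Stabilizers of Stationary Actions of Lattices beyond Furstenberg Measures}
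\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ have finite index in $\SL_d(\OO_S)$, $d\ge4$. If the entropy of a random walk on $\Gamma$ is close enough to the upper bound given by its Lyapunov exponents, then every ergodic stationary action has central stabilizers or is a single finite orbit. This includes the simple random walks on suitable Cayley graphs. Some hypothesis on the walk is necessary: every lattice in $\SL_d(\R)$, $d\ge3$, carries a finitely supported generating measure with an ergodic stationary action whose stabilizers are infinite and of infinite index.
\end{abstract}

\maketitle

\section*{Introduction}

Stuck and Zimmer \cite{SZ} found a dichotomy for irreducible lattices in higher-rank semisimple Lie groups with property $(T)$: the stabilizers of an ergodic measure-preserving action are almost surely finite or almost surely of finite index. Property $(T)$ was removed by Dogon, Glasner, Gorfine, Hanany and Levit \cite{DGGHL} for nonuniform lattices, and by Machado and Yifrach \cite{MY} in general.

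Boutonnet and Houdayer \cite{BH}, Creutz \cite{Cr}, and Bader, Boutonnet, Houdayer and Peterson \cite{BBHP} carried the dichotomy over to stationary actions. Creutz's theorem covers the strongly irreducible lattices in semisimple groups having a connected simple factor of higher rank.

These theorems are about Furstenberg measures, which are built so that the Poisson boundary of the ambient group is stationary for the lattice. Their proofs rely on the Lebesgue measure class on that boundary. They do not apply to the simple random walk on a Cayley graph of $\SL_d(\Z)$.

For special linear groups we replace this requirement by an inequality. Let $\OO_S$ be the ring of $S$-integers of a number field. For a measure $\mu$ on $\SL_d(\OO_S)$, let $h(\mu)$ be its asymptotic entropy and $\lambda^v_1\ge\dots\ge\lambda^v_d$ its Lyapunov exponents at $v\in S$, and put
\[
\Delta(\mu)=\sum_{v\in S}\sum_{i<j}(\lambda_i^v-\lambda_j^v)-h(\mu)\ \ge 0 .
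\]
Our main result is Theorem \ref{T:main}:

\begin{theorem*}
Let $\Gamma<\SL_d(\OO_S)$ have finite index, $d\ge4$. Let $\mu$ be a generating probability measure on $\Gamma$ with finite first moment such that, at some archimedean place $v$,
\[
\Delta(\mu)<\min\big(\lambda^v_1-\lambda^v_2,\ \lambda^v_{d-1}-\lambda^v_d\big).
\]

Then every ergodic $\mu$-stationary action of $\Gamma$ has central stabilizers almost everywhere or is a single finite orbit.
\end{theorem*}

Furstenberg measures with finite first moment have $\Delta=0$ and satisfy the hypothesis. So do the uniform measures on all large balls of an explicit length function. This gives the dichotomy for symmetric finitely supported walks (Corollary \ref{C:balls}).

One might expect the dichotomy to hold for every generating measure. Theorem \ref{T:counter} shows that it does not:

\begin{theorem*}
Let $\Gamma<\SL_d(\R)$ be a lattice, $d\ge3$.

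There are a finitely supported generating probability measure $\mu$ on $\Gamma$ and an ergodic $\mu$-stationary action whose stabilizers are almost surely infinite and of infinite index.
\end{theorem*}

On $\SL_d(\Z)$, $d\ge4$, both behaviors occur for measures with the same finite support (Corollary \ref{C:same}).

The first theorem enlarges the class of measures in \cite{Cr} only for the lattices named in it. We prove no rigidity statement for $d=3$, for cocompact lattices or for other algebraic groups. The measures in the second theorem are not symmetric.

\subsection*{Recurrence along Small Subgroups}

Instead of inducing to the ambient group, we count. Under the entropy hypothesis, exponentially many typical positions of the walk share their first $d-2$ rows. Hence every set of positive measure returns to itself under many elements $g$ for which the image of $g-1$ lies in a prescribed plane (Theorem \ref{T:rec}). Closed paths of such returns put an element of this form in the stabilizers (Theorem \ref{T:cycle}). A commutator then produces unipotents.

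\subsection*{Ping-Pong along Random Words}

For the second theorem we construct a subgroup of infinite index which contains $w^{-1}\gamma w$ for every position $w$ on a set of trajectories of positive probability (Theorem \ref{T:thin}). Since the measure is generating, almost every trajectory spells out every relation of $\Gamma$. So ping-pong cannot be played letter by letter. We show that the words on which it breaks down have a growth rate independent of the number of generators added, and control their interaction by induction on scales.

\subsection*{Related Work}

Stationary random subgroups of the ambient Lie group were studied by Fr\k{a}czyk and Gelander \cite{FG}, and we use their device of averaging the conjugates of one subgroup. Bader, Gelander and Levit \cite{BGL} proved that confined subgroups of irreducible higher-rank lattices have finite index. Cascioli, Gilabert Vio and Silva \cite{CGS} built nontrivial stationary random subgroups of wreath products and of Thompson's group $F$ from infinitely supported measures. We know of no earlier proof or counterexample for the dichotomy for a finitely supported generating measure on a higher-rank lattice.

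Passing from recurrence to unipotents by commutators, and from there to finite index, is the strategy of Glasner and Lederle \cite{GL}; see also Bekka \cite{Be} and \cite{DGGHL}. For invariant measures the recurrence is Poincar\'e's. What is new here is obtaining it from entropy. Adding high powers to a measure, so that the exponents grow while the entropy stays bounded, is due to Kaimanovich and Le Prince \cite{KL}. The pivots of Section \ref{S:thin} are inspired by those of Gou\"ezel \cite{Go}.

\section{Lattices, Entropy and Stationary Actions}

\subsection{Stationary Actions}

A probability measure $\mu$ on a countable group $\Gamma$ is \textbf{generating} when its support generates $\Gamma$ as a semigroup. A \textbf{stationary action} is a Borel action on a standard probability space $(X,\nu)$ with $\mu*\nu=\nu$. The normalized restriction of $\nu$ to an invariant set of positive measure is again stationary.

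A \textbf{stationary random subgroup} is a stationary measure for the conjugation action on the compact space $\Sub(\Gamma)$ of subgroups. The law of the stabilizer in a stationary action is one.

\begin{lemma}\label{L:max}
For generating $\mu$, a stationary probability measure on a countable set is carried by finite orbits and is uniform on each.
\end{lemma}
\begin{proof}
In an orbit of positive measure, the points of largest mass form a finite nonempty set. By stationarity this set is invariant under the support of $\mu$, hence under $\Gamma$.
\end{proof}

\subsection{Measures of Large Entropy}

Through Section \ref{S:stab}, $k$ is a number field with ring of integers $\OO$, and $S$ is a finite set of places containing the archimedean ones. We take $d\ge4$ and $V=k^d$, and $\Gamma$ is a finite index subgroup of $\SL_d(\OO_S)$. It is a finitely generated lattice in $G=\prod_{v\in S}\SL_d(k_v)$, and by strong approximation it projects densely to every proper subproduct.

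Write $|\cdot|_v$ for the normalized absolute value, which is the square of the modulus at a complex place. The Haar measure of a ball in $k_v$ is then comparable to its radius. Write $\|\cdot\|_v$ for the standard Euclidean, Hermitian or maximum norms and their operator norms, again squared at complex places. Let $K<G$ be the compact group preserving these norms.

The measure $\mu$ on $\Gamma$ will be generating and have \textbf{finite first moment}: $\int\log\|g\|_v\,d\mu(g)<\infty$ for $v\in S$. The number of elements of $\Gamma$ of norm at most $R$ at all $v\in S$ is polynomially bounded in $R$, so $\mu$ has finite entropy. We use two standard limit theorems. If $t$ has law $\mu^{*n}$ then, in probability as $n\to\infty$,
\begin{gather}
-\tfrac1n\log\mu^{*n}(t)\to h(\mu),\label{E:shannon}\\
\tfrac1n\log\|\wedge^jt\|_v\to\sigma_j^v\quad\text{and}\quad\tfrac1n\log\|(\wedge^jt)y\|_v\to\sigma_j^v\quad\text{for each }0\ne y\in\wedge^jk_v^d.\label{E:lln}
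\end{gather}
The first is the Shannon theorem \cite{KV}. The second is the law of large numbers for strongly irreducible matrix products \cite[Chapter 4]{BQ}. The Lyapunov exponents are $\lambda_j^v=\sigma_j^v-\sigma_{j-1}^v$, where $\sigma^v_0=\sigma^v_d=0$. Set
\[
\chi(\mu)=\sum_{v\in S}\sum_{i<j}(\lambda_i^v-\lambda_j^v)=2\sum_{v\in S}\sum_j\sigma_j^v,\qquad\qquad\Delta(\mu)=\chi(\mu)-h(\mu).
\]

\begin{definition}\label{D:large}
A generating measure $\mu$ with finite first moment has \textbf{large entropy} when there is an archimedean place $v_0$ with
\[
\Delta(\mu)<\min\big(\lambda^{v_0}_1-\lambda^{v_0}_2,\ \lambda^{v_0}_{d-1}-\lambda^{v_0}_d\big).
\]
\end{definition}

The inverse transpose replaces $\lambda_j^v$ by $-\lambda^v_{d+1-j}$ and so preserves this condition. Every consequence of it for $V$ therefore holds also for $V^*$.

Call $\mu$ a \textbf{Furstenberg measure} when the $K$-invariant probability measure on the flag variety of $G$ is $\mu$-stationary. The next statement serves only to compare our hypothesis with that of \cite{Cr}.

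\begin{proposition}
A generating Furstenberg measure with finite first moment has large entropy. No generating Furstenberg measure is finitely supported.
\end{proposition}
\begin{proof}
Represent a flag by unit vectors $y_j^v\in\wedge^jk_v^d$. Minus the logarithm of the Jacobian of $g$ at this flag is $2\sum_{v,j}\log\|(\wedge^jg)y_j^v\|_v$. By Furstenberg's formula for the exponents \cite[Chapter 4]{BQ}, the Furstenberg entropy of the flag variety is then $\chi(\mu)$. It is at most $h(\mu)$ \cite{KV}, so $\Delta(\mu)\le0$. At an archimedean place the exponents are distinct, because $\Gamma$ is strongly irreducible and proximal on each exterior power \cite{GR}.

For the second claim, identify $k_v^d$ with Euclidean $\R^m$ at an archimedean place. Stationarity on projective space reads $\sum_g\mu(g)|g^{-1}x|^{-m}=|x|^{-m}$. On a generic real line, nonproportional positive definite forms have different complex zeros. If the sum is finite, analytic continuation towards these zeros shows that each form $|g^{-1}x|^2$ is proportional to $|x|^2$. Then the support of $\mu$ lies in a compact subgroup of $\SL_d(k_v)$ and cannot generate $\Gamma$.
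\end{proof}

\subsection{Finitely Supported Measures}

Define
\[
\ell(g)=\max_{v\in S,\ 0<j<d}\frac{\log\|\wedge^jg\|_v}{j(d-j)},\qquad\qquad\tau=2|S|\sum_{j}j(d-j)=\frac{|S|(d^3-d)}{3}.
\]
The function $\ell$ on $G$ is proper, subadditive, symmetric and bi-$K$-invariant. Let $G(T)=\{\ell\le T\}$, let $\Gamma(T)=\Gamma\cap G(T)$, and let $\mu_T$ be the uniform measure on the finite set $\Gamma(T)$. Write $\pi$ for the regular representation of $\Gamma$.

\begin{proposition}\label{P:balls}
A generating measure $\mu$ with finite first moment has large entropy if
\begin{equation}\label{E:crit}
-2\log\|\pi(\mu)\|>(\tau-2)\int\ell\,d\mu .
\end{equation}

For all large $T$, the measure $\mu_T$ is generating and satisfies \eqref{E:crit}.
\end{proposition}
\begin{proof}
By Jensen's inequality the Shannon entropy of $\mu^{*n}$ is at least $-\log\|\mu^{*n}\|_2^2$. This gives Avez's bound $h(\mu)\ge-2\log\|\pi(\mu)\|$. Put $T=\int\ell\,d\mu$ and $\delta_j^v=j(d-j)T-\sigma_j^v$, which is nonnegative by submultiplicativity. Then \eqref{E:crit} gives $\Delta(\mu)+2\sum_{v,j}\delta_j^v=\tau T-h(\mu)<2T$. Hence, for all $v$ and $0<j<d$,
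\[
\lambda_j^v-\lambda_{j+1}^v=2\sigma_j^v-\sigma_{j-1}^v-\sigma_{j+1}^v\ge2T-2\delta_j^v>\Delta(\mu).
\]

We turn to $\mu_T$, which is generating for large $T$ as $\Gamma$ is finitely generated. In Cartan coordinates the Haar density is at most a constant times $\prod_{v,j}\|\wedge^jg\|_v^2$, and is comparable to it away from the walls. So $\vol\,G(T)\asymp e^{\tau T}$ for large $T$. Fix a compact symmetric identity neighborhood $O\subseteq G(1)$ whose translates $O\gamma$, $\gamma\in\Gamma$, are disjoint.

By the Howe--Moore theorem \cite{HM}, $G\actson G/\Gamma$ is mixing. So $\sum_\gamma\vol(gO\cap O\gamma)$ tends to a positive constant as $g\to\infty$. Its integral over $G(T-2)$ is at most $|\Gamma(T)|\vol(O)^2$. Therefore $|\Gamma(T)|\ge ce^{\tau T}$ for some $c>0$ and all large $T$.

Spreading nonnegative functions on $\Gamma$ over the sets $O\gamma$ shows that $\|\pi(1_{\Gamma(T)})\|$ is at most a constant times the norm of convolution by $1_{G(T+2)}$ on $L^2(G)$. Matrix coefficients of $K$-invariant unit vectors in $L^2(G)$ are bounded by the Harish-Chandra function $\Xi$, which lies in $L^p(G)$ for every $p>2$ \cite{CHH}. So this norm is at most $\int_{G(T+2)}\Xi\le C_pe^{\tau T(1-1/p)}$.

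Thus $\|\pi(\mu_T)\|\le C_p'e^{-\tau T/p}$. Choosing $p>2$ with $2\tau/p>\tau-2$ gives \eqref{E:crit} for large $T$.
\end{proof}

\section{Counting Typical Positions}

In this section we fix an arbitrary basis $e_1,\dots,e_d$ of $V$, with matrix units $\ee_{ij}$ and standard flag $\xi_0$. In this basis the entries of all elements of $\Gamma$ lie in one fractional ideal $\mathfrak a$ of $\OO_S$, which is discrete in $\prod_{v\in S}k_v$.

\subsection{Generic Flags}

Let $F_v$ be the variety of full flags in $k_v^d$. At an archimedean place we regard $F_v$ and $\SL_d(k_v)$ as real varieties. Then $F_v$ is irreducible. Also $\Gamma$ is Zariski dense in $\SL_d(k_v)$, since in the standard basis it contains all elementary matrices over a nonzero ideal of $\OO$. The following argument goes back to Furstenberg.

\begin{lemma}\label{L:tight}
Let $\Omega_v\subseteq F_v$ be nonempty Zariski open sets and let $\delta>0$. There are compact sets $C_v\subseteq\Omega_v$ such that $\mu^{*n}\{t:t\xi_0\in C_v\text{ for all }v\in S\}>1-\delta$ for infinitely many $n$.
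\end{lemma}
\begin{proof}
Given a stationary measure on $F_v$, consider the irreducible Zariski closed sets of positive mass and of least possible dimension. Distinct ones have null intersection, so the largest mass among them is attained, and by finitely many. By stationarity $\Gamma$ permutes these. By Zariski density their union is $F_v$, so one of them is $F_v$. Hence proper Zariski closed sets are null.

A limit point of $\frac1N\sum_{n\le N}\mu^{*n}*\delta_{\xi_0}$ on $\prod F_v$ is stationary, so it gives full mass to $\prod\Omega_v$. It therefore gives mass more than $1-\delta$ to a product of open sets with compact closures $C_v\subseteq\Omega_v$. The portmanteau theorem finishes the proof.
\end{proof}

\subsection{Regular Elements}

If the leading principal minors of $t$ are nonzero, then $t=L(t)D(t)U(t)$ uniquely, with $L(t)$ lower unipotent, $D(t)=\mathrm{diag}(D_1(t),\dots,D_d(t))$ and $U(t)$ upper unipotent. The map $L\mapsto L\xi_0$ identifies the lower unipotent matrices with a Zariski open subset of $F_v$, the \textbf{big cell}. Under this identification $L(t)=t\xi_0$.

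\begin{definition}
Fix $\eps>0$ and, for each $v\in S$, a compact subset of the big cell. The set $T_n$ of \textbf{regular elements} consists of those $t\in\Gamma$ such that, for every $v\in S$, the matrix $L(t)$ lies in the given compact set,
\[
\big|\log|D_i(t)|_v-n\lambda_i^v\big|\le\eps n\ \text{ for all }i,\qquad\text{and}\qquad\|U(t)^{\pm1}\|_v\le e^{\eps n}.
\]
\end{definition}

\begin{lemma}\label{L:many}
Let $\Gamma\actson(X,\nu)$ be stationary, $\nu(E)>0$ and $\gamma\in\Gamma$. Let $\Omega_v\subseteq F_v$ be nonempty Zariski open sets with $\Omega_v$ and $\gamma\Omega_v$ in the big cell.

There are compact sets $C_v\subseteq\Omega_v$ with the following property. Let $\eps>0$ and define $T_n$ using the sets $C_v\cup\gamma C_v$. For infinitely many $n$ there are $x\in X$ and $A_n\subseteq\Gamma$ such that $|A_n|\ge\frac12\nu(E)e^{n(h(\mu)-\eps)}$ and every $t\in A_n$ satisfies
\[
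tx\in E,\qquad L(t)\in C_v\ \text{ for all }v\in S,\qquad t\in T_n,\qquad\gamma t\in T_n .
\]
\end{lemma}
\begin{proof}
Take $C_v$ from Lemma \ref{L:tight} with $\delta=\nu(E)/4$. We have
\[
t(e_1\wedge\dots\wedge e_j)=D_1(t)\cdots D_j(t)\,L(t)(e_1\wedge\dots\wedge e_j),
\]
and each entry in row $j$ of $U(t)$ is zero or is a $j\times j$ minor of $t$ divided by $D_1(t)\cdots D_j(t)$. So by \eqref{E:lln}, the probability that $t\xi_0\in C_v$ for all $v$ while $t\notin T_n$ or $\gamma t\notin T_n$ tends to zero.

By stationarity $\nu(E)=\int\mu^{*n}\{t:tx\in E\}\,d\nu(x)$, so some $x$ has $\mu^{*n}\{t:tx\in E\}\ge\nu(E)$. By \eqref{E:shannon}, for infinitely many $n$ the elements with the required properties and with $\mu^{*n}(t)\le e^{-n(h(\mu)-\eps)}$ have total mass at least $\nu(E)/2$.
\end{proof}

\subsection{Cells}

Fix an archimedean place $v_0$ and write $\alpha_v=\lambda^v_{d-1}-\lambda^v_d$.

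\begin{proposition}\label{P:cells}
There is a constant $c_0=c_0(d,|S|)$ such that, for large $n$, the set $T_n$ can be partitioned into at most $e^{n(\chi(\mu)-\alpha_{v_0}+c_0\eps)}$ \textbf{cells} with the following property. Elements $t,t'$ of one cell have the same first $d-2$ rows, and
\begin{equation}\label{E:cell}
t't^{-1}=L(t')\,\big(\mathrm{diag}(1,\dots,1,a,a^{-1})+c\,\ee_{d-1,d}\big)\,L(t)^{-1},
\end{equation}
where $\frac12\le|a|_v\le2$ for all $v\in S$ and $|c|_v\le1$ for all $v\in S\setminus\{v_0\}$.
\end{proposition}
\begin{proof}
Here $C$ denotes constants independent of $n$. For $t,t'\in T_n$ we have $t't^{-1}=L(t')ML(t)^{-1}$, where $M=D(t')U(t')U(t)^{-1}D(t)^{-1}$ is upper triangular and
\[
|M_{jm}|_v\le Ce^{n(\lambda_j^v-\lambda_m^v+4\eps)}\qquad(j\le m).
\]

Fix $t$, and suppose $t'$ has the same first $j-1$ rows. These rows determine the first $j-1$ rows of $D(t)U(t)$, so the first $j-1$ rows of $M$ are those of the identity. Row $j$ of $t't^{-1}L(t)=L(t')M$ therefore lies in the box
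\[
\big\{y:\ |y_m|_v\le C\text{ for }m<j,\quad|y_m|_v\le Ce^{n(\lambda_j^v-\lambda_m^v+4\eps)}\text{ for }m\ge j,\quad v\in S\big\}.
\]
It also lies in the lattice $\mathfrak a^dL(t)$, and it determines row $j$ of $t'$. These lattices are uniformly discrete because $L(t)$ stays in a compact set, and the sides of the box are bounded below. So the number of lattice points is at most a constant times the volume of the box. Hence, given the first $j-1$ rows of an element of $T_n$, there are at most
\[
C\exp\Big(n\sum_{v\in S}\sum_{m>j}(\lambda_j^v-\lambda_m^v)+4d|S|\eps n\Big)
\]
possibilities for row $j$. The first $d-2$ rows thus take at most $C\exp\big(n(\chi(\mu)-\sum_v\alpha_v+4d^2|S|\eps)\big)$ values.

When $t$ and $t'$ share these rows, $M$ has the shape in \eqref{E:cell}, with
\[
a=\frac{D_{d-1}(t')}{D_{d-1}(t)},\qquad\qquad c=\frac{D_{d-1}(t')}{D_d(t)}\big(U(t')_{d-1,d}-U(t)_{d-1,d}\big).
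\]
Subdivide according to the integer parts of $\log_2|D_{d-1}(t)|_v$, $v\in S$. This costs a factor polynomial in $n$ and gives the bounds on $a$. For each $v\ne v_0$, split the range of $U(t)_{d-1,d}$ in $k_v$ into at most $Ce^{n(\alpha_v+3\eps)}$ sets of diameter at most $e^{-n(\alpha_v+2\eps)}$, and subdivide accordingly. This gives the bounds on $c$.
\end{proof}

Counting all $d$ rows and comparing with Lemma \ref{L:many} shows that $\Delta(\mu)\ge0$.

We call $|c|_{v_0}$ the \textbf{size} of the quotient \eqref{E:cell}. Quotients of size at most $R$ lie in a compact subset of $G$ that does not depend on $n$. So there are at most $m(R)$ of them, for some finite $m(R)$ independent of $n$.

Quotients of large size are nearly of rank one at $v_0$. For $L$ in the big cell of $F_{v_0}$ put
\[
\zeta(L)=L_{d,d-1},\qquad x(L)=Le_{d-1}=e_{d-1}+\zeta(L)e_d,\qquad J(L)=L\ee_{d-1,d}L^{-1}=x(L)\otimes\varphi_L,
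\]
where $\varphi_L$ is the last row of $L^{-1}$. Then
\begin{equation}\label{E:J}
J(L)\,x(L')=\big(\zeta(L')-\zeta(L)\big)\,x(L),
\end{equation}
and, at the place $v_0$,
\begin{equation}\label{E:limit}
c^{-1}t't^{-1}\to J(L)\qquad\text{as }L(t),L(t')\to L\text{ and }|c|_{v_0}\to\infty .
\end{equation}

\section{Recurrence Theorems}

In this section and the next, $\mu$ has large entropy and $v_0$ is as in Definition \ref{D:large}. Then $h(\mu)>\chi(\mu)-\alpha_{v_0}$. We fix $\eps$ so small that $h(\mu)-\eps>\chi(\mu)-\alpha_{v_0}+c_0\eps$. The ratio of $|A_n|$ to the number of cells then tends to infinity.

For a two-dimensional subspace (a \textbf{plane}) $W\subseteq V$ and a subspace $W'\subseteq V$ of codimension two, define the subgroups
\[
\Gamma_W=\{g\in\Gamma:(g-1)V\subseteq W\},\qquad\qquad\Gamma^{W'}=\{g\in\Gamma:g|_{W'}=\mathrm{id}\}.
\]
Duality exchanges the two families. If $W=\langle e_{d-1},e_d\rangle$, the quotients \eqref{E:cell} belong to $\Gamma_W$. Call $g\in\Gamma$ a \textbf{return} to a set $E$ when $gE\cap E\ne\emptyset$.

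\subsection{Returns along a Plane}

\begin{theorem}\label{T:rec}
Let $\Gamma\actson(X,\nu)$ be stationary, $\nu(E)>0$ and $W$ a plane.
\begin{enumerate}
\item[(a)] No nonzero vector of $V$ is fixed by all returns to $E$ in $\Gamma_W$.
\item[(b)] The restrictions to $W$ of these returns generate $\End_k(W)$ as a $\Q$-algebra.
\end{enumerate}

Dually, the returns to $E$ in $\Gamma^{W'}$ have no common nonzero fixed covector, and they generate $\End_k(V/W')$ as a $\Q$-algebra.
\end{theorem}
\begin{proof}
Choose the basis so that $W=\langle e_{d-1},e_d\rangle$.

\emph{Claim}: Let $\Omega$ be a nonempty Zariski open subset of the big cell of $F_{v_0}$. There are $L\in\Omega$, returns $g_i\in\Gamma_W$ and real numbers $r_i\to\infty$ such that $g_i/r_i$ converges at $v_0$ to a nonzero multiple of $J(L)$, while $g_i$ stays bounded at the other places of $S$.

Apply Lemma \ref{L:many} with $\gamma=e$, with $\Omega_{v_0}=\Omega$, and with the big cell at the other places. Every element of $A_nA_n^{-1}$ is a return. Given $i$, split $C_{v_0}$ into finitely many sets of diameter at most $1/i$. For a suitable large $n$, more than $m(i)$ elements $t\in A_n$ lie in one cell and have $L(t)$ in one of these sets. Two of them have a quotient $g_i$ of size greater than $i$. Let $r_i$ be the modulus at $v_0$ of its coefficient $c$. Passing to a subsequence and using \eqref{E:limit} proves the claim.

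(a) Let $0\ne y\in V$. The row $\varphi_L$ is an arbitrary row with last entry $1$, so $\Omega=\{L:\varphi_L(y)\ne0\}$ is nonempty. For the corresponding returns, $g_iy/r_i$ has a nonzero limit. So they do not all fix $y$.

(b) Let $\mathcal A$ be the $\Q$-algebra in question. Then $\mathcal A\otimes\R$ is a closed subalgebra of $\prod_{v\mid\infty}M_2(k_v)$. Let $\mathcal A_0$ be its intersection with the factor $M_2(k_{v_0})$. By the claim, $\mathcal A_0$ contains a nonzero multiple of $J(L)|_W$ for a set of values $\zeta(L)$ that is Zariski dense in the real variety $k_{v_0}$. Two nonzero nilpotent $2\times2$ matrices with different images generate the full matrix algebra. So $\mathcal A_0$ spans $M_2(k_{v_0})$ over $k_{v_0}$.

If $v_0$ is real, this says $\mathcal A_0=M_2(k_{v_0})$. Suppose $v_0$ is complex and $\mathcal A_0\ne M_2(\mathbb C)$. Then $\mathcal A_0\cap i\mathcal A_0$ is a proper ideal of $M_2(\mathbb C)$, hence zero, and $\mathcal A_0$ is a real form. As it contains nilpotents, it is conjugate to $M_2(\R)$. The images of its nilpotents then lie on one circle in $\mathbb P^1(\mathbb C)$, contrary to Zariski density. So $\mathcal A_0=M_2(k_{v_0})$ in both cases.

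Every $\Q$-linear functional on $\End_k(W)$ has the form $\mathrm{Tr}_{k/\Q}\circ\beta$ with $\beta$ linear over $k$. If it vanishes on $\mathcal A$, then $\mathrm{Tr}_{k_{v_0}/\R}\circ\beta$ vanishes on $M_2(k_{v_0})$, so $\beta=0$. Hence $\mathcal A=\End_k(W)$.
\end{proof}

\subsection{Closed Paths of Returns}

\begin{theorem}\label{T:cycle}
Let $\nu$ be a stationary random subgroup of $\Gamma$ and let $\gamma\in\Gamma$ be a nonscalar element with $\nu\{H:\gamma\in H\}>0$.

Then there is a plane $W$ with $\nu\{H:H\cap\Gamma_W\ne\{e\}\}>0$.
\end{theorem}
\begin{proof}
Choose the basis so that $e_d$ is not an eigenvector of $\gamma$, and let $W=\langle e_{d-1},e_d\rangle$. Suppose the conclusion fails. Then $E=\{H:\gamma\in H,\ H\cap\Gamma_W=\{e\}\}$ has positive measure.

\emph{Generic flags.} Let $\Omega_v$ be the set of flags $\xi$ such that $\xi$ and $\gamma\xi$ lie in the big cell and, if $v=v_0$, also $\zeta(\xi)\ne\zeta(\gamma\xi)$. We check that $\Omega_{v_0}$ is nonempty. If the hyperplane of $\xi$ is $\ker\varphi$, then
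\[
\zeta(\xi)=-\frac{\varphi(e_{d-1})}{\varphi(e_d)},\qquad\qquad\zeta(\gamma\xi)=-\frac{\varphi(\gamma^{-1}e_{d-1})}{\varphi(\gamma^{-1}e_d)}.
\]
If these agreed identically, we would have $e_{d-1}\cdot\gamma^{-1}e_d=e_d\cdot\gamma^{-1}e_{d-1}$ in the symmetric algebra of $V$. Unique factorization would then make $e_d$ an eigenvector. So Lemma \ref{L:many} applies to $E$, $\gamma$ and the $\Omega_v$. Let $C_v$ be the compact sets it provides.

\emph{Ping-pong.} Let $\xi\in C_{v_0}$. By \eqref{E:J}, the map $J(\gamma\xi)J(\xi)$ has rank one, and its image $[x(\gamma\xi)]$ is not in its kernel. Choose a small closed ball around $[x(\gamma\xi)]$ in projective space that misses the kernel. Every matrix close enough to $J(\gamma\xi)J(\xi)$ maps this ball into the concentric ball of half the radius. So no nonempty product of such matrices is scalar.

By \eqref{E:limit}, there are therefore a neighborhood $O$ of $\xi$ and a number $R$, both independent of $n$, such that
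\begin{equation}\label{E:pp}
g_1'g_1g_2'g_2\cdots g_p'g_p\ne e\qquad(p\ge1)
\end{equation}
whenever all the factors are quotients \eqref{E:cell} of size greater than $R$, the $g_i$ having both $L$-terms in $O$ and the $g_i'$ having both in $\gamma O$. Cover $C_{v_0}$ by finitely many such neighborhoods, and let $R$ be the largest of the corresponding numbers.

\emph{A closed path.} Take $n$ large, with a subgroup $H$ and a set $A_n$ from Lemma \ref{L:many}, so that $tHt^{-1}\in E$ for $t\in A_n$. Keeping a fixed proportion of $A_n$, we may assume that all $L(t)$ lie in one neighborhood $O$. Partition $A_n$ in two ways: by the cell of $t$, and by the cell of $\gamma t$.

As long as some class of either partition has between $1$ and $m(R)$ remaining elements, delete them. The number of deleted elements is at most $2m(R)$ times the number of cells, which is less than $|A_n|$. So some elements remain. Each remaining $t$ has a remaining partner $t'$ in its first class with $tt'^{-1}$ of size greater than $R$. It also has one in its second class with $(\gamma t)(\gamma t')^{-1}$ of size greater than $R$.

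Move to a partner in the second class and in the first class alternately. By finiteness we obtain a closed path $t_0,t_1,\dots,t_{2p}=t_0$ with $p\ge1$, beginning with a move in the second class. Each $h_i=t_i^{-1}\gamma t_i$ lies in $H$, and
\[
t_0\big(h_0h_1^{-1}h_2h_3^{-1}\cdots h_{2p-2}h_{2p-1}^{-1}\big)t_0^{-1}=\prod_{i=0}^{p-1}\big(\gamma t_{2i}t_{2i+1}^{-1}\gamma^{-1}\big)\big(t_{2i+1}t_{2i+2}^{-1}\big).
\]
The left side lies in $t_0Ht_0^{-1}$. The right side lies in $\Gamma_W$ and is nontrivial by \eqref{E:pp}. This contradicts $t_0Ht_0^{-1}\in E$.
\end{proof}

\section{Stabilizers for Measures of Large Entropy}\label{S:stab}

\begin{theorem}\label{T:srs}
Let $\mu$ have large entropy and let $\nu$ be a $\mu$-stationary random subgroup of $\Gamma$.

Then almost every subgroup is central or has finite index.
\end{theorem}

We first produce unipotent elements and then show that they force finite index.

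\subsection{Unipotent Elements}

For a subgroup $H<\Gamma$ set
\[
\NN(H)=\{Y\in\End_k(V):Y^2=0\text{ and }1+mY\in H\text{ for some integer }m\ge1\}.
\]
Then $\NN(gHg^{-1})=g\NN(H)g^{-1}$. Since $d\ge4$, every plane $W$ lies in a subspace $W'$ of codimension two. For such a pair set
\[
\UU(W,W')=\{Y\in\End_k(V):YV\subseteq W,\ YW'=0\}\cong\mathrm{Hom}_k(V/W',W).
\]
Any two elements of this space have product zero, so $\NN(H)\cap\UU(W,W')$ is a $\Q$-subspace.

\begin{lemma}\label{L:zeroone}
For almost every $H$ the following holds. If $\NN(H)$ contains a nonzero element of some $\UU(W,W')$, then it contains every nilpotent endomorphism of rank one.
\end{lemma}
\begin{proof}
Fix $W\subseteq W'$ and write $\UU=\UU(W,W')$. Let $M$ be a $\Q$-subspace such that $E=\{H:\NN(H)\cap\UU=M\}$ has positive measure. Conjugation by $g\in\Gamma_W$ acts on $\UU$ as $Y\mapsto gY$, and conjugation by $g\in\Gamma^{W'}$ acts as $Y\mapsto Yg^{-1}$. Returns to $E$ in either group preserve $M$. By Theorem \ref{T:rec}, $M$ is stable under $\End_k(W)$ on the left and $\End_k(V/W')$ on the right. So $M=0$ or $M=\UU$.

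There are only countably many triples $(W,W',M)$. Hence almost surely $\NN(H)$ contains every $\UU(W,W')$ that it meets nontrivially.

Each $\UU(W,W')$ contains nilpotents $x\otimes f$ of rank one. Two such nilpotents with the same $f$, or with the same $x$, lie in a common $\UU(W,W')$. Any two, say $x\otimes f$ and $x'\otimes f'$, are linked in this way through $x''\otimes f$ and $x''\otimes f'$, where $0\ne x''\in\ker f\cap\ker f'$.
\end{proof}

\begin{proposition}\label{P:unip}
If $H$ is noncentral with positive probability, then with positive probability $\NN(H)$ contains every nilpotent endomorphism of rank one.
\end{proposition}
\begin{proof}
By Theorem \ref{T:cycle} and countability, there are a plane $W$ and an element $\gamma=1+Y\in\Gamma_W$ with $Y\ne0$ and $\nu\{H:\gamma\in H\}>0$. Choose $W'\supseteq W$ of codimension two. By Lemma \ref{L:zeroone} it suffices to show that
\[
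E=\{H:\gamma\in H,\ \NN(H)\cap\UU(W,W')=0\}
\]
is null.

Suppose it is not. The dual form of Theorem \ref{T:rec}(a), applied to a nonzero row of $Y$, gives a return $g\in\Gamma^{W'}$ with $Yg^{-1}\ne Y$. Some $H\in E$ then contains both $\gamma$ and $g\gamma g^{-1}=1+Yg^{-1}$. So it contains
\[
\gamma^{-1}g\gamma g^{-1}=1+\gamma^{-1}Y(g^{-1}-1).
\]
The last term is a nonzero element of $\UU(W,W')$, contradicting $H\in E$.
\end{proof}

\subsection{From Unipotents to Finite Index}

We use two known theorems.
\begin{itemize}
\item For $d\ge3$, the elementary matrices over a nonzero ideal of $\OO$ generate a finite index subgroup of $\SL_d(\OO)$ (Bass--Milnor--Serre \cite{BMS} and Tits \cite{Ti}).
\item For nonarchimedean $v$, every proper open subgroup of $\SL_d(k_v)$ is compact (Tits; see Prasad \cite{Pr}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{T:srs}]
Suppose the theorem fails. Restricting $\nu$ to an invariant set, we may assume that $H$ is almost surely noncentral and of infinite index. By Proposition \ref{P:unip} and a second restriction, we may assume that $\NN(H)$ almost surely contains all nilpotents of rank one.

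Since $\OO$ is a finitely generated abelian group, $H$ then contains the elementary matrices over $m\OO$ for some $m\ge1$. So $H\cap\SL_d(\OO)$ has finite index in $\SL_d(\OO)$. If $S$ has no finite places, this is already a contradiction.

Otherwise, let $G_f$ be the product of the groups $\SL_d(k_v)$ over the finite places of $S$, and let $K_f=K\cap G_f$. The group $\SL_d(\OO)$ consists of the elements of $\SL_d(\OO_S)$ projecting into $K_f$, and its projection is dense in $K_f$. So the closure $\overline H$ of the projection of $H$ to $G_f$ is open.

The group $G_f$ has only countably many open subgroups. Indeed, if an open subgroup has noncompact projection to a factor, then it projects onto that factor. Its intersection with the factor is then open and normal, hence is the whole factor. So every open subgroup is the product of some factors with a compact open subgroup of the product of the others.

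By Lemma \ref{L:max}, $\overline H$ is almost surely normalized by a finite index subgroup of $\Gamma$. That subgroup projects densely to $G_f$. So $\overline H$ is open and normal, and equals $G_f$. Hence $\SL_d(\OO_S)=H\cdot\SL_d(\OO)$, and
\[
[\SL_d(\OO_S):H]=[\SL_d(\OO):H\cap\SL_d(\OO)]<\infty,
\]
a contradiction.
\end{proof}

\section{Ping-Pong along Random Words}\label{S:thin}

This section is independent of the previous ones and has its own notation. Norms are Euclidean operator norms.

\begin{theorem}\label{T:thin}
Let $\Gamma<\SL_d(\R)$, $d\ge2$, be discrete and Zariski dense, and let $\mu_0$ be a finitely supported generating probability measure on $\Gamma$.

Then there are $a_1,\dots,a_K\in\Gamma$, an element $\gamma\in\Gamma$ of infinite order and a subgroup $H<\Gamma$ of infinite index such that, for $\frac{15}{16}\le s<1$, the measure
\[
\mu^{(s)}=(1-s)\mu_0+\frac sK\sum_{i=1}^K\delta_{a_i}\qquad\text{satisfies}\qquad\inf_n\ (\mu^{(s)})^{*n}\{g:\gamma\in gHg^{-1}\}>0 .
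\]
\end{theorem}

Our alphabet consists of the \textbf{short letters} $\Sigma=\mathrm{supp}\,\mu_0\cup(\mathrm{supp}\,\mu_0)^{-1}$ and the \textbf{long letters} $a_1^{\pm1},\dots,a_{K+2}^{\pm1}$. Words are formal strings, subwords are consecutive, and $|X|$ is the length of $X$. Inside a norm, or in a statement such as $X=\pm1$, a word stands for its value in $\Gamma$.

The constants are chosen in the order $C_1$, $C_2$, $\eps$, $K$, $\kappa$, $\theta$. In particular the first three do not depend on $K$.

\subsection{Letters in General Position}

\begin{lemma}\label{L:letters}
There is $C_1\ge1$, depending only on $\Gamma$, such that for each $K$ there is $\kappa\in(0,1)$ with the following property. For arbitrarily small $\theta>0$ one can choose $a_1,\dots,a_{K+2}\in\Gamma$, and for each long letter $a$ a unit vector $x_a$ and a unit covector $f_a$, such that:
\begin{enumerate}
\item[(L1)] $\big\|a/\|a\|-x_a\otimes f_a\big\|\le\theta$ for long $a$, and $\|c\|\|c^{-1}\|\le\theta^{-C_1}$ for every letter $c$.
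\item[(L2)] $|f_ax_b|\ge\kappa$ for long letters $a,b$ with $b\ne a^{-1}$.
\item[(L3)] For every $X\in\Gamma$ there is a set $B(X)$ of at most $8d^2$ long letters such that, for long $a,b\notin B(X)$,
\[
\|f_aX\|\ge\kappa\|X\|,\qquad\|Xx_b\|\ge\kappa\|X\|,\qquad|f_aXx_b|\ge\kappa\|X\|,
\]
except that the last inequality may fail when $b=a^{-1}$ and $X=\pm1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A Zariski dense subgroup of $\SL_d(\R)$ contains an element whose eigenvalues have distinct moduli \cite[Chapter 6]{BQ}. Let $g_0$ be the square of such an element. We take $a_i=g_ig_0^mg_i^{-1}$, choosing the $g_i\in\Gamma$ first and $m$ last.

As $m\to\infty$, each $a/\|a\|$ converges to a matrix $x_a\otimes f_a$ of rank one. The error is $O(e^{-\beta m})$, and $\|a\|\|a^{-1}\|=O(e^{\beta'm})$, where $\beta,\beta'>0$ depend only on $g_0$. So (L1) holds for large $m$, with $\theta=e^{-\beta m/2}$ and $C_1=2\beta'/\beta+1$.

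The point $\xi_a=([x_a],[f_{a^{-1}}])$ lies in the irreducible variety $I=\{([x],[f]):fx=0\}$. The pair $(\xi_{a_i},\xi_{a_i^{-1}})$ is the translate by $g_i$ of a fixed pair whose $\SL_d(\R)$-orbit is Zariski dense in $I\times I$. So the $g_i$ can be chosen to make the family $(\xi_a)$ satisfy any finite list of nonempty Zariski open conditions. We impose the following.
\begin{itemize}
\item Any $d$ of the $x_a$ are independent, as are any $d$ of the $f_a$, and $f_ax_b\ne0$ for $b\ne a^{-1}$.
\item For any $2d^2$ distinct long letters $u_1,v_1,\dots,u_{d^2},v_{d^2}$, the functionals $X\mapsto f_{u_i^{-1}}Xx_{v_i}$ vanish together only at $X=0$.
\item For any $d^2$ distinct long letters $u_i$, the functionals $X\mapsto f_{u_i^{-1}}Xx_{u_i}$ vanish together only on scalars.
\end{itemize}
The last two conditions are nonempty because the matrices $x\otimes f$ span all matrices, and those with $fx=0$ span the traceless ones.

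The matrices $X/\|X\|$ with $X\in\Gamma\setminus\{\pm1\}$ stay away from the scalars. Indeed, if $X_i/\|X_i\|\to\pm1$, then determinants give $\|X_i\|\to1$, and discreteness gives $X_i=\pm1$ eventually. By compactness there is now $\kappa\in(0,1)$, independent of $m$, such that (L2) holds and such that for every $X\in\Gamma$:
\begin{itemize}
\item fewer than $d$ letters have $\|f_aX\|<\kappa\|X\|$, and fewer than $d$ have $\|Xx_a\|<\kappa\|X\|$;
\item a maximal family of disjoint pairs $(u,v)$ with $u\ne v$ and $|f_{u^{-1}}Xx_v|<\kappa\|X\|$ has fewer than $d^2$ members;
\item if $X\ne\pm1$, fewer than $d^2$ letters have $|f_{u^{-1}}Xx_u|<\kappa\|X\|$.
\end{itemize}
Let $B(X)$ consist of the letters just listed, for one choice of maximal family, together with their inverses.
\end{proof}

Put $\eta=\kappa^2/2$. We always take $\theta\le(\eta/2)^8$.

\subsection{Collapsible Words and Pivots}

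\begin{definition}
A word is \textbf{reduced} when it has no subword $aXa^{-1}$ with $a$ long and $X=\pm1$. Here $X$ may be empty.

The \textbf{collapsible} words form the smallest class that contains the empty word, is closed under concatenation, and contains $cX$ and $Xc$ whenever it contains $X$ and $c\in\Sigma\cup B(X)$.
\end{definition}

A collapsible word of length $r\ge1$ is built by $r$ additions of a letter and at most $r-1$ concatenations of nonempty words. These steps form a rooted plane tree with fewer than $2r$ vertices, and each addition allows at most $2(|\Sigma|+8d^2)$ choices. So there is $C_2$, depending only on $|\Sigma|$ and $d$, such that
\begin{equation}\label{E:count}
\text{at most $C_2^{\,r}$ collapsible words have length at most $r$.}
\end{equation}

\begin{definition}
A \textbf{marking} of a word is a decomposition $Y_0c_1Y_1\cdots c_rY_r$ into long letters $c_i$, the \textbf{pivots}, and possibly empty words $Y_i$, the \textbf{blocks}, such that every block is collapsible and \textbf{transverse}:
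\[
\|f_{c_i}Y_ix_{c_{i+1}}\|\ge\eta\|Y_i\| .
\]
Here the undefined factors $f_{c_0}$ and $x_{c_{r+1}}$ are omitted. A pivot is \textbf{firm} when both adjacent blocks are empty.
\end{definition}

Every reduced word has a marking. Start by declaring all long letters to be pivots, so that the blocks are collapsible. If a block $X$ is not transverse, then by (L3) an adjacent pivot lies in $B(X)$. \textbf{Unmark} that pivot, merging it and its two neighboring blocks into one block, which is again collapsible. Repeat until all blocks are transverse.

\begin{lemma}\label{L:pingpong}
\begin{enumerate}
\item[(a)] A marked word with at least one pivot has value different from $\pm1$.
\item[(b)] Let $W=c_1Y_1\cdots c_rY_r$ be marked with $r\ge1$, and let $R$ be a word with $2C_1|R|\le r-1$. If $a\ne c_1^{-1}$ and $b\notin B(WR)$ are long letters, then $|f_aWRx_b|\ge\eta\|WR\|$.
\end{enumerate}
\end{lemma}
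\begin{proof}
Let $W$ be as in (b) and put $\Pi=\prod_{i=1}^r\|c_i\|\|Y_i\|$. By (L1), $\|\wedge^2c_i\|\le\theta\|c_i\|^2$, so $\|\wedge^2W\|\le\theta^r\Pi^2$.

Suppose $z_i$ is a unit vector with $|f_{c_i}Y_iz_i|\ge\frac34\eta\|Y_i\|$. By (L1), the vector $c_iY_iz_i$ has norm at least $\frac\eta2\|c_i\|\|Y_i\|$, and its normalization $z_{i-1}$ is within $3\theta/\eta\le\eta/4$ of $\pm x_{c_i}$. If $i>1$, transversality shows that $z_{i-1}$ satisfies the same hypothesis with index $i-1$. Transversality of $Y_r$ provides a starting vector $z=z_r$. Hence $\|Wz\|\ge(\eta/2)^r\Pi$, and $Wz/\|Wz\|$ is within $\eta/4$ of $\pm x_{c_1}$.

(a) For a marked word $Y_0W$ we get $\|Y_0Wz\|\ge(\eta/2)^{r+1}\|Y_0\|\Pi$. Therefore
\[
\frac{\|\wedge^2(Y_0W)\|}{\|Y_0W\|^2}\le\theta^r(2/\eta)^{2r+2}<1 .
\]

(b) Let $y=WRx_b$. By (L3), $\|y\|\ge\kappa\|WR\|\ge\kappa\|Wz\|/\|R^{-1}\|$. So the sine of the angle between $Wz$ and $y$ is at most
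\[
\frac{\|\wedge^2W\|\,\|R\|\,\|R^{-1}\|}{\kappa\|Wz\|^2}\le\kappa^{-1}\theta^{r/2-C_1|R|}\le\kappa^{-1}\theta^{1/2}.
\]
Thus $y/\|y\|$ is within $\eta/4+2\kappa^{-1}\theta^{1/2}\le\kappa/2$ of $\pm x_{c_1}$. By (L2), $|f_ay|\ge\frac\kappa2\|y\|\ge\eta\|WR\|$.
\end{proof}

Transposing all matrices gives the mirror image of (b), with left and right exchanged.

\subsection{Concatenating Sound Words}

Set $\eps=\dfrac1{200(2C_1+5)}$.

\begin{definition}
A word $Q$ of length $N\ge1$ is \textbf{sound} when
\begin{enumerate}
\item[(S1)] no subword of $Q$ of length at least $\eps N$ occurs in a collapsible word of length at most $3N$;
\item[(S2)] every family of disjoint collapsible subwords of $Q$ has total length at most $N/4$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{P:sound}
A nonempty reduced word that is a concatenation of sound words has value different from $\pm1$.
\end{proposition}
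\begin{proof}
Call the sound words \emph{pieces}, and mark each of them separately. By (S2), at most a quarter of the letters of a piece are not pivots. So at least a quarter are firm pivots.

The \emph{weight} of the junction between two consecutive pieces is the larger of their lengths. We remove the junctions one at a time, in nondecreasing order of weight. At each stage the remaining junctions cut the word into marked \emph{stretches}.

\emph{Claim}: When a junction of weight $N$ is removed, the union of the two adjacent stretches can be marked so that at most $N/200$ letters cease to be firm pivots, all of them within $2N$ letters of the junction.

The weights add up to at most twice the length of the word. So the claim leaves a pivot at the end, and Lemma \ref{L:pingpong}(a) applies. We prove the claim by induction along the order of removal. Note that all pieces in the two adjacent stretches have length at most $N$.

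\emph{The case $\eps N\le1$.} By (S1), a piece of length at most $1/\eps$ has no nonempty collapsible subword, so all its letters are pivots. Inductively, all letters of both stretches are pivots. The empty block at the junction is transverse by (L2), and nothing is lost.

\emph{The case $\eps N>1$.} By symmetry, assume that the piece $P$ to the right of the junction has length $N$. Let $U$ be the stretch to the left.

An earlier junction that caused a loss within $2N$ letters of the present one lies within $4N$ letters of it. The pieces adjacent to such junctions have length at most $N$, so they lie in an interval of length $10N$. Hence the weights of these junctions add up to at most $20N$, and their losses to at most $N/10$. It follows that $P$ still contains more than $N/8$ firm pivots. If $|U|>2N$, so do the last $2N$ letters of $U$, since they contain whole pieces of total length at least $N$.

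Let $X$ be the block across the junction. Initially it is the concatenation of two blocks, so it is collapsible. While $X$ is not transverse, unmark the pivot $b$ to its right if $b\in B(X)$, and otherwise unmark the pivot $a$ to its left. We show that throughout this process
\begin{enumerate}
\item[(i)] fewer than $\eps N$ letters of $X$ lie to the right of the junction;
\item[(ii)] fewer than $2C_1\eps N+2$ of the firm pivots of $U$ have been unmarked.
\end{enumerate}
By (i), the pivot $b$ exists. If $b\notin B(X)$ and $X$ is not transverse, then by (L3) the pivot $a$ exists and lies in $B(X)$. So the process is defined and $X$ stays collapsible.

To check (i), consider the initial state or a state just after unmarking on the right. Fewer than $\eps N+1<N/8$ pivots of $P$ have been unmarked in this process, so $X$ ends inside $P$. By (ii) and the inequality $2C_1\eps N+2<N/8$, the block $X$ contains at most $2N$ letters of $U$. So $X$ is collapsible of length at most $3N$, and (S1) for $P$ gives (i).

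To check (ii), suppose we are about to unmark a firm pivot $a$ of $U$ that has $r\ge2C_1\eps N+1$ pivots of $U$ to its right. Cut $X=WR$ at the junction. Since $a$ is firm, $W$ inherits from $U$ a marking $c_1Y_1\cdots c_rY_r$. Since the word is reduced, $a\ne c_1^{-1}$. By (i), $2C_1|R|\le r-1$, and by the rule of the process $b\notin B(X)$. Lemma \ref{L:pingpong}(b) says that $X$ is transverse, so the process had already stopped. This proves (ii).

The process ends in a marking. The only letters that cease to be firm pivots are those unmarked and the two pivots adjacent to the final block. All of them lie in $P$ or in the last $2N$ letters of $U$. Their number is at most
\[
(2C_1\eps N+2)+\eps N+2\le(2C_1+5)\eps N=N/200.\qedhere
\]
\end{proof}

\subsection{Random Words}

By \eqref{E:count}, at most $3C_2^3$ letters occur in collapsible words of length at most $3$. Take $K\ge3C_2^3$. After renumbering, neither $\gamma=a_{K+1}$ nor $\gamma'=a_{K+2}$ nor their inverses are among these letters. The one-letter words $\gamma^{\pm1}$ and $\gamma'^{\pm1}$ are then sound.

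Call a word in $\Sigma\cup\{a_1,\dots,a_K\}$ \textbf{typical} when each of its nonempty prefixes is sound and has a sound inverse word. Prefixes of typical words are typical, including the empty word.

Form an infinite random word from independent letters. With probability $1-s$ a letter is short with law $\mu_0$, and otherwise it is uniform in $\{a_1,\dots,a_K\}$. The value of the prefix of length $n$ has law $(\mu^{(s)})^{*n}$.

\begin{lemma}\label{L:typical}
If $K$ is large enough in terms of $\eps$ and $C_2$, then for all $s\ge\frac{15}{16}$ there is positive probability that every prefix of the random word is typical.
\end{lemma}
\begin{proof}
Let $\mathcal G_N$ be the event that at most $N/8$ of the first $N$ letters are short, and that at least half of any $\lceil\eps N\rceil$ consecutive letters among them are long. By Hoeffding's inequality, $\mathcal G_N$ fails with probability at most $(N+1)e^{-c\eps N}$, for an absolute constant $c>0$. Choose $M$ so that these bounds add up to at most $\frac12$ over $N>M$. Conditioning on the first $M$ letters being long guarantees $\mathcal G_N$ for $N\le M$, and can only make the other $\mathcal G_N$ more likely. So $\mathcal G=\bigcap_N\mathcal G_N$ has probability at least $p_0=\frac12(15/16)^M$, which does not depend on $K$.

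Prescribed letters at prescribed positions, at least $j$ of them long, occur with probability at most $K^{-j}$. By \eqref{E:count}, the probability that $\mathcal G$ holds and the prefix of length $N$ violates (S1) is at most $N\cdot3NC_2^{3N}K^{-\eps N/2}$.

For (S2), there are at most $3^N$ families of disjoint intervals, and at most $C_2^N$ ways to fill such a family with collapsible words. On $\mathcal G$, a violating family contains at least $N/8$ long letters. This gives the bound $(3C_2)^NK^{-N/8}$.

The same bounds hold for the inverse of the prefix. Their sum over $N\ge1$ tends to zero as $K\to\infty$, so it is eventually less than $p_0$.
\end{proof}

\subsection{The Subgroup}

\begin{proof}[Proof of Theorem \ref{T:thin}]
Fix $K$ as in Lemma \ref{L:typical}, and let $H$ be generated by the elements $w^{-1}\gamma w$ with $w$ typical. The lemma gives the required lower bound, and $\gamma$ has infinite order by Proposition \ref{P:sound}. We show that $H$ contains no positive power of $\gamma'$, so that it has infinite index.

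Call a word \emph{admissible} when it has the form
\[
q_1^{-1}\gamma^{\pm1}p_1\ q_2^{-1}\gamma^{\pm1}p_2\ \cdots\ q_r^{-1}\gamma^{\pm1}p_r\qquad(r\ge0,\ \ p_i,q_i\text{ typical})
\]
and has no subword $\gamma X\gamma^{-1}$ or $\gamma^{-1}X\gamma$ with $X=\pm1$.

Let $h\in H$, and write it as a product of as few factors $w^{-1}\gamma^{\pm1}w$ as possible. This word is admissible. Otherwise, deleting the two offending letters would preserve the value and make two of the factors trivial. So there is a shortest admissible word $Z$ with value $\pm h$.

\emph{Claim}: $Z$ is reduced.

Suppose not, and take a shortest subword $aXa^{-1}$ with $a$ long and $X=\pm1$. By admissibility, $a\ne\gamma^{\pm1}$.

If $a\in\{a_1,\dots,a_K\}$, then $a$ lies in some $p_i$, and $a^{-1}$ lies in some $q_j^{-1}$ with $j>i$. Deleting $aXa^{-1}$ replaces $p_i$ and $q_j$ by prefixes and removes everything between them. The values of the subwords between the remaining letters $\gamma^{\pm1}$ change at most by sign. So we get a shorter admissible word with value $\pm h$, a contradiction.

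If $a^{-1}\in\{a_1,\dots,a_K\}$, then $a$ lies in some $q_i^{-1}$, and $a^{-1}$ lies in some $p_j$ with $j\ge i$. Then $X$ is a nonempty concatenation of typical words, inverses of typical words and letters $\gamma^{\pm1}$. It is reduced because the subword was shortest. By Proposition \ref{P:sound}, $X\ne\pm1$, a contradiction. This proves the claim.

The letters $\gamma'^{\pm1}$ do not occur in $Z$. So for $j\ge1$ the word $Z\gamma'^{-j}$ is a nonempty reduced concatenation of sound words. By Proposition \ref{P:sound} its value is not $\pm1$, and hence $h\ne\gamma'^j$.
\end{proof}

\section{Stationary Actions of Lattices}

\subsection{Measures Satisfying the Dichotomy}

\begin{theorem}\label{T:main}
Let $\Gamma<\SL_d(\OO_S)$ have finite index, $d\ge4$, and let $\mu$ be a measure of large entropy on $\Gamma$.

Let $\Gamma\actson(X,\nu)$ be an ergodic $\mu$-stationary action.

Then either almost every stabilizer is central, or $\nu$ is the uniform measure on a finite orbit.
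\end{theorem}
\begin{proof}
Apply Theorem \ref{T:srs} to the law of the stabilizer. By ergodicity, the stabilizers are almost surely central or almost surely of finite index. In the second case almost every orbit is finite, so $\nu$ is carried by one orbit. It is uniform there by Lemma \ref{L:max}.
\end{proof}

\begin{corollary}\label{C:balls}
For all large $T$, the conclusion of Theorem \ref{T:main} holds for the simple random walk on $\Gamma$ with respect to the finite symmetric generating set $\Gamma(T)$.
\end{corollary}
\begin{proof}
By Proposition \ref{P:balls}, $\mu_T$ has large entropy.
\end{proof}

\subsection{Measures Violating the Dichotomy}

\begin{theorem}\label{T:counter}
Let $\Gamma<\SL_d(\R)$ be a lattice, $d\ge3$. Let $\mu_0$ be a finitely supported generating probability measure on $\Gamma$, and let $\mu=\mu^{(s)}$ be as in Theorem \ref{T:thin}, with $\frac{15}{16}\le s<1$.

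Then $\mu$ is finitely supported and generating, and there is an ergodic $\mu$-stationary action whose stabilizers are almost surely infinite and of infinite index.
\end{theorem}
\begin{proof}
By Borel's density theorem, Theorem \ref{T:thin} applies. The support of $\mu$ is finite and contains that of $\mu_0$. Finite index subgroups of $\Gamma$ are finitely generated, so the subgroups of infinite index form a closed invariant set $X\subseteq\Sub(\Gamma)$.

Any limit point of $\frac1N\sum_{n\le N}\mu^{*n}*\delta_H$ is a stationary measure on $X$ giving positive mass to the clopen set $E=\{H'\in X:\gamma\in H'\}$. The continuous affine function $\nu\mapsto\nu(E)$ on the stationary measures of $X$ attains its maximum at an extreme point $\nu$. This $\nu$ is ergodic. Since $\nu(E)>0$ and $\gamma$ has infinite order, almost every $H'$ is infinite.

The stabilizer of $H'$ is its normalizer, which is therefore infinite. If the normalizer had finite index, it would be a lattice in $\SL_d(\R)$ with an infinite normal subgroup of infinite index. Margulis' normal subgroup theorem \cite[Chapter IV]{Ma} excludes this.
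\end{proof}

\begin{corollary}\label{C:same}
Let $\Gamma<\SL_d(\Z)$ have finite index, $d\ge4$.

There are two generating probability measures on $\Gamma$ with the same finite support such that the conclusion of Theorem \ref{T:main} holds for one and fails for the other.
\end{corollary}
\begin{proof}
In Theorem \ref{T:thin}, take for $\mu_0$ a generating measure $\mu_T$ satisfying \eqref{E:crit}. The measures $\mu^{(s)}$, $0<s<1$, all have the same support. Both sides of \eqref{E:crit} are continuous in $s$, so $\mu^{(s)}$ has large entropy for small $s$, and Theorem \ref{T:main} applies. For $s\ge\frac{15}{16}$, Theorem \ref{T:counter} applies.
\end{proof}

\end{document}
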